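\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb}
\newcommand{\mcl}{\mathcal}
\newcommand{\frk}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}
\newcommand{\bdy}{\partial}
\newcommand{\lo}{\underline\omega}
\newcommand{\hi}{\overline\omega}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\title{A short proof of the existence and uniqueness of the\\ Liouville quantum gravity metric for $\gamma\in(0,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gwynne and Miller proved that for $\gamma\in(0,2)$ Liouville first passage percolation converges, and that its limit is characterized up to a constant factor by the axioms of a $\gamma$-Liouville quantum gravity metric. We give a short proof of this theorem, starting as they do from the known existence of subsequential limits. Given two candidate metrics, we lower the field along a small ring with gaps in it, which forces nearby geodesics to cross the gaps. One of the two metrics gives a gap the smaller width at least half of the time. A first moment computation then improves one of the two optimal bi-Lipschitz constants, unless the metrics are proportional. The proof uses neither confluence of geodesics nor the counting argument of Ding and Gwynne, and it does not need to locate pairs of points at which the optimal constants are nearly attained.
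\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\gamma\in(0,2)$ and let $h$ be a whole-plane Gaussian free field (GFF). \emph{Liouville quantum gravity} (LQG) is the random geometry with formal metric tensor $e^{\gamma h}(dx^2+dy^2)$. Since $h$ has no pointwise values, its distance function must be obtained by approximation. Ding, Dub\'edat, Dunlap and Falconet~\cite{DDDF} proved tightness for a natural approximation scheme. Dub\'edat, Falconet, Gwynne, Pfeffer and Sun~\cite{DFGPS} showed that the subsequential limits satisfy a short list of axioms. Gwynne and Miller~\cite{GM} completed the construction by showing that these axioms determine the metric. Ding and Gwynne~\cite{DG} later found a second proof of this last step, which has a simpler core and also covers the critical and supercritical phases. Both proofs are long. The purpose of this paper is to give a short proof of the theorem of~\cite{GM}.

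We first recall the approximation scheme. Let $d_\gamma>2$ be the dimension exponent of~\cite{DGdim} and put
\[
\xi:=\frac{\gamma}{d_\gamma},\qquad Q:=\frac2\gamma+\frac\gamma2 .
\]
A \emph{GFF plus a (bounded) continuous function} is the sum of a whole-plane GFF and a random (bounded) continuous function on $\BB C$, coupled in any way. In the bounded case, let $h_\ep^*$ be the convolution of $h$ with the heat kernel $(\pi\ep^2)^{-1}e^{-|\cdot|^2/\ep^2}$. \emph{Liouville first passage percolation} (LFPP) is the metric
\[
D_h^\ep(z,w):=\inf_P\int_0^1e^{\xi h_\ep^*(P(t))}|P'(t)|\,dt ,
\]
where $P$ ranges over piecewise $C^1$ paths from $z$ to $w$. Write $h_r(z)$ for the average of $h$ on $\bdy B_r(z)$. For a whole-plane GFF with $h_1(0)=0$, the $D_h^\ep$-distance between the two vertical sides of $[0,1]^2$ is a random variable, whose median we call $\frk a_\ep$.

\begin{thm}[Convergence of LFPP, {\cite[Theorem 1.1]{GM}}]\label{thm-lfpp}
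Let $h$ be a GFF plus a bounded continuous function. As $\ep\to0$, the metrics $\frk a_\ep^{-1}D_h^\ep$ converge in probability, locally uniformly on $\BB C\times\BB C$. The limit is a metric and is a measurable function of $h$.
\end{thm}

Apart from textbook facts about the GFF~\cite{She}, we quote three results: the two parts of Theorem~\ref{thm-input}, and Lemma~\ref{lem-annuli}. All three are also inputs to~\cite{GM}. No result of~\cite{GM} or~\cite{DG} is used.

\subsection{Axiomatic characterization}

A \emph{continuous metric} is a metric on $\BB C$ whose topology is the Euclidean one. The set of such metrics carries the topology of local uniform convergence. For a continuous metric $d$ and an open set $V$, the \emph{internal distance} $d(z,w;V)$ is the infimum of the $d$-lengths of paths from $z$ to $w$ in $V$. For continuous $f:\BB C\to\BB R$, we let $(e^{\xi f}\cdot d)(z,w)$ be the infimum of $\int e^{\xi f(P(t))}\,dt$ over paths $P$ from $z$ to $w$ parameterized by $d$-length.

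Consider a measurable map $h\mapsto D_h$ from distributions on $\BB C$ to continuous metrics. Following~\cite{GM}, we call it a \emph{(strong) $\gamma$-LQG metric} if it has the following properties for every GFF plus a continuous function $h$.
\begin{enumerate}[I.]
\item \textbf{Length space.} A.s., $D_h(\cdot,\cdot;\BB C)=D_h$.
\item \textbf{Locality.} For each deterministic open set $V$, the restriction $h|_V$ a.s.\ determines $D_h(\cdot,\cdot;V)$.
\item \textbf{Weyl scaling.} A.s., $D_{h+f}=e^{\xi f}\cdot D_h$ simultaneously for all continuous $f$.
\item \textbf{Coordinate change.} For each $r>0$ and $z\in\BB C$, a.s.\ $D_h(r\cdot+z,r\cdot+z)=D_{h(r\cdot+z)+Q\log r}$.
\end{enumerate}
We call $D$ and $\wt D$ \emph{proportional} if there is a deterministic $C>0$ such that a.s.\ $\wt D_h=CD_h$, for every GFF plus a continuous function $h$.

\begin{thm}[Existence and uniqueness, {\cite[Theorem 1.2]{GM}}]\label{thm-strong}
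There is a $\gamma$-LQG metric $D$ such that the limit in Theorem~\ref{thm-lfpp} is a.s.\ $D_h$, for each $h$ as in that theorem. Any two $\gamma$-LQG metrics are proportional.
\end{thm}

\subsection{Weak LQG metrics and reduction to a uniqueness statement}

Subsequential limits of LFPP are not known in advance to satisfy Axiom IV. A \emph{weak $\gamma$-LQG metric} is defined by Axioms I--III and the following two substitutes.
\begin{enumerate}
\item[IV$'$.] \textbf{Translation invariance.} For each $z\in\BB C$, a.s.\ $D_{h(\cdot+z)}=D_h(\cdot+z,\cdot+z)$.
\item[V.] \textbf{Tightness across scales.} There are \emph{scaling constants} $\frk c_r>0$ such that, for a whole-plane GFF $h$, the laws of $\frk c_r^{-1}e^{-\xi h_r(0)}D_h(r\cdot,r\cdot)$, $r>0$, form a tight family, and every limit point of this family is carried by continuous metrics. Moreover, for some $A>1$ we have $A^{-1}t^A\le\frk c_{tr}/\frk c_r\le At^{-A}$ for all $r>0$ and $t\in(0,1)$.
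\end{enumerate}
A strong metric is a weak metric with $\frk c_r=r^{\xi Q}$. Indeed, the rescaled metric in Axiom V is then $D_{h(r\cdot)-h_r(0)}$, whose law does not depend on $r$.

\begin{thm}[{\cite[Theorems 1.2 and 1.5]{DFGPS}}, building on~\cite{DDDF}]\label{thm-input}\leavevmode
\begin{enumerate}[(i)]
\item There are deterministic $\frk b_\ep>0$ with the following property. For each sequence of $\ep$'s tending to $0$ there are a subsequence and a weak $\gamma$-LQG metric $D$ such that $\frk b_\ep^{-1}D_h^\ep\to D_h$ in probability along the subsequence, for every GFF plus a bounded continuous function $h$.
\item For any weak $\gamma$-LQG metric, $\frk c_{tr}/\frk c_r=t^{\xi Q+o(1)}$ as $t\to0$, uniformly in $r$. In particular, $\frk c_r=r^{\xi Q+o(1)}$ both as $r\to0$ and as $r\to\infty$.
\end{enumerate}
\end{thm}

The difficulty of Theorems~\ref{thm-lfpp} and~\ref{thm-strong} lies in the next statement, which we prove in Sections~\ref{sec-prelim}--\ref{sec-proof}.

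\begin{thm}[Uniqueness of weak metrics]\label{thm-weak}
Two weak $\gamma$-LQG metrics with the same scaling constants are proportional.
\end{thm}

Let us deduce the main results from it. The reduction follows~\cite[Section 1.4]{GM}.

\begin{lem}\label{lem-strong}
All weak $\gamma$-LQG metrics are strong, and any two of them are proportional.
\end{lem}
\begin{proof}[Proof, assuming Theorem~\ref{thm-weak}]
Let $D$ be a weak metric and let $b>0$. Put $D_h^{(b)}:=D_g(b\cdot,b\cdot)$, where $g:=h(\cdot/b)$. Then $D^{(b)}$ inherits Axioms I--III and IV$'$. Since $g_{br}(0)=h_r(0)$,
\begin{equation}\label{eqn-dilate}
\frk c_{br}^{-1}e^{-\xi h_r(0)}D_h^{(b)}(r\cdot,r\cdot)=\frk c_{br}^{-1}e^{-\xi g_{br}(0)}D_g(br\cdot,br\cdot).
\end{equation}
The ratio $\frk c_{br}/\frk c_r$ is bounded above and below uniformly in $r$, so $D^{(b)}$ satisfies Axiom V with the constants $\frk c_r$. Theorem~\ref{thm-weak} gives $D^{(b)}=k_bD$ for some $k_b>0$. Composing dilations shows that $k_{bb'}=k_bk_{b'}$.

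Take $r=1$ in~\eqref{eqn-dilate}, with $h$ a whole-plane GFF such that $h_1(0)=0$. We find that the law of $(k_b/\frk c_b)D_h$ belongs to the family in Axiom V. Hence $k_b/\frk c_b$ is bounded away from $0$ and $\infty$, uniformly in $b$. By Theorem~\ref{thm-input}(ii), $k_b^n=k_{b^n}=b^{n(\xi Q+o(1))}$ as $n\to\infty$, so $k_b=b^{\xi Q}$. Applying $D^{(b)}=b^{\xi Q}D$ to the field $h(b\cdot)$ gives
\[
D_h(b\cdot,b\cdot)=b^{\xi Q}D_{h(b\cdot)}=D_{h(b\cdot)+Q\log b}.
\]
Together with Axiom IV$'$, this is Axiom IV. In particular every weak metric admits the scaling constants $r^{\xi Q}$, so Theorem~\ref{thm-weak} applies to any two of them.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-lfpp} and~\ref{thm-strong}, assuming Theorem~\ref{thm-weak}]
Uniqueness is contained in Lemma~\ref{lem-strong}. For convergence we must fix the multiplicative constant. Let $D$ be a weak metric, let $h$ be a whole-plane GFF with $h_1(0)=0$, and let $X(h)\in(0,\infty)$ be the $D_h$-distance between the vertical sides of $[0,1]^2$. We claim that $X(h)$ has a unique median $m(D)$.

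Suppose that $m<m'$ are both medians. Then $\BB P[X\le m]=1/2$ and $\BB P[m<X<m']=0$. Let $g=f-f_1(0)$ with $f\in C_c^\infty(\BB C)$. The laws of $h$ and $h+g$ are equivalent, and $|\log X(h+g)-\log X(h)|\le\xi\|g\|_\infty$ by Weyl scaling. So if $\xi\|g\|_\infty<\log(m'/m)$, the event $\{X\le m\}$ is a.s.\ unchanged when $g$ is added to $h$. By iteration, the same holds without the restriction on $\|g\|_\infty$. Expand $h$ in a Dirichlet-orthonormal basis consisting of such functions $g$. Up to a null set, $\{X\le m\}$ is then a tail event for the i.i.d.\ coefficients, which contradicts Kolmogorov's zero-one law.

It follows that $\frk a_\ep/\frk b_\ep\to m(D)$ along any subsequence as in Theorem~\ref{thm-input}(i). Along this subsequence, $\frk a_\ep^{-1}D_h^\ep\to D_h/m(D)$ in probability for every GFF plus a bounded continuous function. By Lemma~\ref{lem-strong}, $D/m(D)$ is a strong metric which does not depend on the subsequence. This proves both theorems.
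\end{proof}

\subsection{Outline}

\noindent\textbf{Main idea of the proof.}
Let $D$ and $\wt D$ be as in Theorem~\ref{thm-weak}. They are bi-Lipschitz equivalent, so after multiplying $\wt D$ by a constant we have
\[
L^{-1}D_h\le\wt D_h\le LD_h
\]
with both constants optimal. Suppose that $L>1$. If $P$ is a unit speed $D_h$-geodesic from $z$ to $w$, call $L(t-s)-\wt D_h(P(s),P(t))$ the \emph{saving} of the segment $P|_{[s,t]}$. The savings of disjoint segments add up to at most $YD_h(z,w)$, where
\[
Y:=L-\wt D_h(z,w)/D_h(z,w).
\]
We will contradict the optimality of $L$ by showing that $Y$ is a.s.\ larger than a positive constant which does not depend on $z,w$. This rests on two observations.

The first is that we need not search for segments with a saving, because we can build them. Cut a short gap in a horizontal line segment and measure its width in both metrics. One of them, say $\wt D_h$, gives the smaller width with probability at least $1/2$. If we lower the field sharply along the two remaining pieces, then a geodesic which crosses such a gap saves about $L-1$ times its width, or more. We do not know which of the metrics gives the smaller width. This does not matter, since improving either of the two optimal constants is a contradiction.

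The second is that a change of the field in one small ball hardly changes $Y$. So we can compare expectations \emph{on the event that $Y$ is small}, however unlikely that event is. By the Cameron--Martin formula, the expected time which $P$ spends in a good small square is at most a constant times its expected saving near that square. Summing over squares gives
\[
\BB P[Y\le\eta]\le C\,\BB E\big[Y\one_{\{Y\le\eta\}}\big]\le C\eta\,\BB P[Y\le\eta],
\]
and hence $\BB P[Y\le\eta]=0$ for $\eta<1/C$.
\medskip

\noindent\textbf{Section~\ref{sec-prelim}} collects standard consequences of the axioms and of the Markov property, including bi-Lipschitz equivalence. \textbf{Section~\ref{sec-ring}} carries out the first observation, with the gaps placed around a ring. \textbf{Section~\ref{sec-proof}} carries out the second.

\begin{remark}[Relationship to~\cite{GM,DG}]
The plan of improving an optimal bi-Lipschitz constant by subtracting bump functions is due to~\cite{GM}, as is the use of many nearly independent trials within one annulus. The use of a single ring-shaped bump function for all endpoints comes from~\cite{DG}. Each of those proofs has three main parts.
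\begin{itemize}
\item Section 3 of each paper shows that the optimal constants are nearly attained, with uniformly positive probability, at many scales. This step is absent here.
\item Section 5 of each paper builds tubes around the resulting random geodesic segments, and needs estimates for paths near the boundaries of the tubes. Here the shortcuts are deterministic gaps, and the only estimate required is a modulus of continuity.
\item Section 4 of each paper shows that a geodesic is very unlikely to miss the shortcuts. In~\cite{GM} this uses confluence of geodesics~\cite{GMconf}. In~\cite{DG} it uses a count of simultaneous perturbations in many annuli. Here we perturb one annulus at a time and take a first moment.
\end{itemize}
\end{remark}

\begin{remark}[Other related work]
Comparing expectations along a geodesic by means of local modifications goes back to van den Berg and Kesten~\cite{BK} in first passage percolation. The strategy of~\cite{GM,DG} has recently been adapted to Dirichlet forms in~\cite{ABK} and to limits of planar maps in~\cite{OAI}. The overview in~\cite{OAI} describes a weighted count of shortcuts produced by a local change of the field near a nearly extremal geodesic. That is close in spirit to Section~\ref{sec-proof}, and we claim no priority for the idea of a weighted count. We are not aware of an earlier use of the gap construction, or of the symmetry argument which goes with it.
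\end{remark}

\section{Preliminaries}\label{sec-prelim}

From now on $D$ and $\wt D$ are weak $\gamma$-LQG metrics with the same scaling constants, and $h$ is a whole-plane GFF with $h_1(0)=0$. By Weyl scaling, it suffices to prove Theorem~\ref{thm-weak} for this field.

\subsection{Notation and basic facts}\label{sec-notation}

We write $B_r(X)$ for the open Euclidean $r$-neighborhood of a point or set $X$, and $\BB A_{r,s}(x):=\{u:r<|u-x|<s\}$. The diameter of $X$ for a metric $d$ is denoted by $\diam(X;d)$.

\paragraph{The field.} For $V$ open, $\mcl F_V$ is the completed $\sigma$-algebra generated by $h|_V$ modulo additive constants. Axioms II and III, applied to $h-h_s(y)$, show that
\begin{equation}\label{eqn-local}
e^{-\xi h_s(y)}D_h(\cdot,\cdot;V)\text{ is $\mcl F_V$-measurable whenever }\bdy B_s(y)\subset V.
\end{equation}
Modulo constants, the law of $h$ is invariant under translations and dilations. The Dirichlet inner product $(\cdot,\cdot)_\nabla$ is invariant under these maps too. For $f\in C_c^\infty(V)$, the variable $(h,f)_\nabla$ is $\mcl F_V$-measurable and is centered Gaussian with variance $(f,f)_\nabla$. For a functional $F\ge0$ which is unaffected by adding constants to the field, the Cameron--Martin formula reads
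\begin{equation}\label{eqn-cm}
\BB E[F(h)]=\BB E\Big[F(h-f)\,e^{(h,f)_\nabla-\frac12(f,f)_\nabla}\Big].
\end{equation}

\paragraph{Lowering a metric.} Let $d,\wt d$ be continuous length metrics and let $f\ge0$ be bounded and continuous. The following facts are immediate from the definition of $e^{-\xi f}\cdot d$. It lies between $e^{-\xi\|f\|_\infty}d$ and $d$. A path which avoids the support of $f$, except possibly at its endpoints, has the same length for $d$ and for $e^{-\xi f}\cdot d$. If $\wt d\le Ld$, then $e^{-\xi f}\cdot\wt d\le L\,e^{-\xi f}\cdot d$.

\paragraph{Geodesics.} For $r>1$ the variance of $h_r(0)$ is $\log r$. So Axiom V and Theorem~\ref{thm-input}(ii) show that $D_h(0,\bdy B_r(0))\to\infty$ as $r\to\infty$, in probability and hence, by monotonicity, a.s. Thus closed $D_h$-balls are compact, and any two points are joined by a $D_h$-geodesic. The same holds for $D_{h-f}$ if $f$ is bounded and continuous. Geodesics are always parameterized by length.

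\paragraph{Squares.} For $k\in\BB N$, let $\mcl S_k$ be the partition of $\BB C$ into half-open squares of side $16^{-k}$ with corners in $16^{-k}\BB Z^2$. We call $k$ the \emph{generation} of these squares. For a square $S$ with side $r$ and center $x$, put
\[
\varphi_S(u):=x+ru,\qquad B_S:=B_{7r}(x),\qquad A_S:=\BB A_{2r,7r}(x),\qquad\frk m_S:=\frk c_re^{\xi h_{4r}(x)} .
\]
Note that $S\subset\varphi_S(B_1(0))$. The rescaled metrics around $S$ are
\[
d_S:=\frk m_S^{-1}D_h(\varphi_S(\cdot),\varphi_S(\cdot)),\qquad\wt d_S:=\frk m_S^{-1}\wt D_h(\varphi_S(\cdot),\varphi_S(\cdot)).
\]

\subsection{Near-independence for the GFF}

The following fact about the GFF is~\cite[Lemma 3.1(1)]{GMlocal}, with $s_1=1/16$, $s_2=b=1/2$ and radii $16r_k$. It originates in~\cite[Section 4]{MQ}.

\begin{lem}[Concentric annuli]\label{lem-annuli}
For each $\lambda>0$ there are $p\in(0,1)$ and $c>0$ with the following property. Let $y\in\BB C$, let $r_1,\dots,r_K>0$ satisfy $r_{k+1}\le r_k/16$, and let $E_k\in\mcl F_{\BB A_{r_k,8r_k}(y)}$ be events of probability at least $p$. Then with probability at least $1-ce^{-\lambda K}$, at least $K/2$ of these events occur.
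\end{lem}

For the rest of the paper, $\mathbf p$ denotes the value of $p$ for $\lambda=1+6\log16$.

\begin{lem}[Covering by good squares]\label{lem-cover}
Let $\mcl K$ be a set of $K$ integers in $(K,3K]$. For each square $S$ with generation in $\mcl K$, let $E_S\in\mcl F_{A_S}$ be an event of probability at least $\mathbf p$. For each $R>1$, with probability $1-O(R^2e^{-K})$, every point of $B_R(0)$ lies in at least $K/2$ of these squares for which $E_S$ occurs. The implicit constant is universal.
\end{lem}
\begin{proof}
If $S$ has side $r$ and contains $y$, then $A_S\subset\BB A_{r,8r}(y)$. By Lemma~\ref{lem-annuli}, the conclusion fails at a given point $y$ with probability at most $ce^{-K}16^{-6K}$. Whether it fails depends only on which square of $\mcl S_{3K}$ contains $y$, and $O(R^216^{6K})$ such squares meet $B_R(0)$.
\end{proof}

\begin{lem}[Small disjoint balls]\label{lem-balls}
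Let $y_1,\dots,y_N\in\BB C$ be distinct. As $\rho\to0$,
\[
\sup\Big|\BB P\Big[\bigcap_jF_j\Big]-\prod_j\BB P[F_j]\Big|\to0,
\]
where the supremum is over all choices of events $F_j\in\mcl F_{B_\rho(y_j)}$.
\end{lem}
\begin{proof}
Fix $s>0$ such that the balls $B_s(y_j)$ have disjoint closures, and normalize $h$ on a circle which avoids them. By the Markov property, $h=h^j+\frk h^j$ on $B_s(y_j)$, where the $\frk h^j$ are harmonic and the $h^j$ are zero-boundary GFFs, independent of each other and of $(\frk h^j)_j$. Fix $\chi\in C_c^\infty(B_2(0))$ equal to $1$ on $B_1(0)$. For $\rho<s/2$, put
\[
g^j:=\chi\big((\cdot-y_j)/\rho\big)\,\big(\frk h^j-\frk h^j(y_j)\big).
\]
The gradient of $g^j$ stays bounded as $\rho\to0$, so a.s.\ $(g^j,g^j)_\nabla=O(\rho^2)$. Apply the Cameron--Martin formula conditionally on $(\frk h^j)_j$ and use bounded convergence. This shows that the total variation distance between the laws of $(h^j+g^j)_j$ and $(h^j)_j$ tends to $0$. The latter law is a product measure, and $h^j+g^j$ agrees with $h$ on $B_\rho(y_j)$ up to a constant.
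\end{proof}

\subsection{A uniform modulus of continuity}

Suppose we are given non-decreasing functions $\lo,\hi:(0,1]\to(0,\infty)$ with $\hi(0+)=0$. Put $a:=\lo(1)$ and fix $\delta\in(0,1)$ with $\hi(\delta)\le a/2$. We call a continuous length metric $d$ \emph{regular} if the following hold for all $u\in\BB A_{3,6}(0)$.
\begin{enumerate}
\item[(R1)] For each $t\in(0,1]$, every path from $u$ of $d$-length less than $\lo(t)$ stays in $B_t(u)$.
\item[(R2)] If $0<|u-v|\le\delta$, then $d(u,v)\le\hi(|u-v|)$.
\end{enumerate}

\begin{lem}\label{lem-regular}
For each $q\in(0,1)$ we can choose $\lo,\hi$ so that, for every square $S$, the event that $d_S$ and $\wt d_S$ are both regular has probability at least $1-q$. This event belongs to $\mcl F_{A_S}$.
\end{lem}
\begin{proof}
The law of $h_{4r}(x)-h_r(x)$ does not depend on $r$ or $x$. So, by Axioms III, IV$'$ and V, the laws of all the metrics $d_S$ and $\wt d_S$ lie in one compact set of laws, each carried by continuous metrics. By tightness and the Arzel\`a--Ascoli theorem, there is $\hi$ such that (R2) fails with probability at most $q/4$ under each of these laws, whatever the value of $\delta$.

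For $m\in\BB N$, the minimum of $d(u,v)$ over $u,v\in\overline{B_7(0)}$ with $|u-v|\ge1/m$ is a continuous functional of $d$, and it is a.s.\ positive under each of our laws. By compactness and the portmanteau theorem, there is $a_m>0$ such that this minimum is less than $a_m$ with probability at most $2^{-m}q/4$ under each law. We may take $a_m$ decreasing. With $\lo(t):=a_{\lceil1/t\rceil}$, condition (R1) fails with probability at most $q/4$. This proves the first assertion.

Condition (R1) says that $d(u,\bdy B_t(u))\ge\lo(t)$, which involves only paths in $\overline{B_1(u)}\subset\BB A_{2,7}(0)$. Given (R1), the paths relevant to (R2) also stay in $B_1(u)$, since $\hi(\delta)<a$. So regularity is determined by $d(\cdot,\cdot;\BB A_{2,7}(0))$, and~\eqref{eqn-local} gives the second assertion.
\end{proof}

\subsection{Bi-Lipschitz equivalence}

The next proposition also follows from~\cite[Theorem 1.6]{GMlocal}. We include a version of that argument, since it is short.

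\begin{prop}\label{prop-bilip}
There is a deterministic $C>0$ such that a.s.\ $C^{-1}D_h\le\wt D_h\le CD_h$.
\end{prop}
\begin{proof}
Apply Lemma~\ref{lem-regular} with $q=1-\mathbf p$, and call $S$ good if $d_S$ and $\wt d_S$ are regular. Put $V_S:=\varphi_S(B_4(0))$ and $C_0:=\lceil8\pi/\delta\rceil$. For a good square, (R1) and (R2) give
\[
D_h(S,\bdy V_S)\ge a\frk m_S,\qquad\diam(\bdy V_S;\wt D_h)\le C_0a\frk m_S .
\]
By Lemma~\ref{lem-cover} and Borel--Cantelli, a.s.\ each bounded set is covered by good squares of generation greater than $K$, for every $K$.

Let $P:[0,T]\to\BB C$ be a $D_h$-geodesic between distinct points $z$ and $w$, and let $K$ be large. For each time $t$, choose a good square $S\ni P(t)$ of generation greater than $K$, and let $J$ be the component of $P^{-1}(V_S)$ containing $t$. Since $V_S$ is too small to contain $P$, we have $|J|\ge a\frk m_S$. From these relatively open intervals extract a minimal cover $J_1,\dots,J_m$ of $[0,T]$, listed from left to right, with corresponding disks $V_1,\dots,V_m$.

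By minimality, each time lies in at most two of the intervals. Also, each of $J_i$ and $J_{i+1}$ contains an endpoint of the other, so each of the disks $V_i$ and $V_{i+1}$ meets the boundary of the other. Their boundary circles must therefore intersect. Hence
\[
\wt D_h(\bdy V_1,\bdy V_m)\le\sum_i\diam(\bdy V_i;\wt D_h)\le C_0\sum_i|J_i|\le2C_0T .
\]
Since $z\in V_1$ and $w\in V_m$, sending $K\to\infty$ gives $\wt D_h(z,w)\le2C_0D_h(z,w)$. The other bound follows by symmetry.
\end{proof}

Let $c_*$ be the largest and $C_*$ the smallest deterministic constant such that a.s.\ $c_*D_h\le\wt D_h\le C_*D_h$. Dividing $\wt D$ by $\sqrt{c_*C_*}$ preserves the axioms and the scaling constants. We may therefore assume that a.s.
\begin{equation}\label{eqn-L}
\wt D_h\le LD_h\qquad\text{and}\qquad D_h\le L\wt D_h ,
\end{equation}
where $L\ge1$ cannot be decreased in either inequality. Theorem~\ref{thm-weak} asserts that $L=1$. \emph{From now on we assume, for a contradiction, that $L>1$.}

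\section{Forcing a geodesic across a gap}\label{sec-ring}

The goal of this section is the following proposition. It says that subtracting a bump function converts the time spent by a geodesic in a square into a comparable saving. For a function $f$ and a square $S$, write $f_S:=f\circ\varphi_S^{-1}$.

\begin{prop}\label{prop-ring}
There are constants $\kappa,\Lambda>0$ and a non-negative $f\in C_c^\infty(\BB A_{2,7}(0))$ such that, for each $k\in\BB N$, the following statement holds either as written or with $D$ and $\wt D$ interchanged. For every $S\in\mcl S_k$ there is an event $E_S$ with three properties.
\begin{enumerate}
\item[(A)] $E_S\in\mcl F_{A_S}$ and $\BB P[E_S]\ge\mathbf p$.
\item[(B)] On $E_S$, we have $(h,f_S)_\nabla-\frac12(f_S,f_S)_\nabla\ge-\Lambda$.
\item[(C)] A.s.\ on $E_S$, the following holds for all $z,w\notin B_S$. If some $D_h$-geodesic from $z$ to $w$ spends time $\tau>0$ in $S$, then for every $D_{h-f_S}$-geodesic $P'$ from $z$ to $w$ there are times $s<t$ such that
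\[
P'([s,t])\subset B_S\qquad\text{and}\qquad L(t-s)-\wt D_{h-f_S}(P'(s),P'(t))\ge\kappa\tau .
\]
\end{enumerate}
\end{prop}

We construct $f$ in Section~\ref{sec-bump}, prove a deterministic form of (C) in Section~\ref{sec-cross}, and define $E_S$ in Section~\ref{sec-event}.

\subsection{The ring and the bump function}\label{sec-bump}

Put $q:=(1-\mathbf p)/3$ and take $\lo,\hi,a,\delta$ from Lemma~\ref{lem-regular} for this $q$. The following choices are deterministic, are made in the order listed, and are symmetric in $D$ and $\wt D$.

\paragraph{The ring.} Choose $n\in\BB N$ so large that $N:=\lceil40(n+2)/\delta\rceil$ satisfies
\begin{equation}\label{eqn-n}
N2^{1-n}\le q .
\end{equation}
For $j\in\BB Z/N\BB Z$, let $y_j:=\frac92e^{2\pi\mathrm ij/N}$. Deform the circle $\bdy B_{9/2}(0)$ inside each disk $B_{1/N}(y_j)$ to obtain a Jordan curve $\Gamma$ which passes through each $y_j$ and is a horizontal segment near it. Let $\Gamma_j$ be the closed arc of $\Gamma$ from $y_j$ to $y_{j+1}$. Its Euclidean diameter is at most $40/N\le\delta/(n+2)$.

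Choose $\rho\in(0,1/N)$ so small that each $\Gamma\cap B_\rho(y_j)$ is the horizontal diameter of $B_\rho(y_j)$, and that the supremum in Lemma~\ref{lem-balls} is at most $2^{-n}$. Distinct arcs meet only at the points $y_j$. So by compactness there is $\zeta\in(0,\rho)$ such that
\begin{equation}\label{eqn-zeta}
\begin{gathered}
\text{if a ball $B_\zeta(u)$ meets $\Gamma_i$ and $\Gamma_{i'}$ with $i\ne i'$, then for some $j$}\\
B_\zeta(u)\subset B_\rho(y_j)\quad\text{and}\quad\{i,i'\}=\{j-1,j\}.
\end{gathered}
\end{equation}

\paragraph{The gaps.} Choose $\beta\in(0,\zeta)$ with $\hi(2\beta)\le\lo(\zeta)/(8N)$. \emph{Gap $j$} is the open horizontal segment from $y_j-\beta$ to $y_j+\beta$. Removing the gaps from $\Gamma$ leaves disjoint closed arcs $I_j\subset\Gamma_j$. The \emph{width} of gap $j$ for a metric $d$ is
\[
W_j(d):=d\big(I_{j-1},I_j;B_\rho(y_j)\big),
\]
the infimum of the $d$-lengths of paths in $B_\rho(y_j)$ from $I_{j-1}$ to $I_j$. The $N$ configurations inside the balls $B_\rho(y_j)$ are translates of one another. This is the reason for making the gaps horizontal: the axioms do not include rotation invariance.

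\paragraph{The bump function.} Put
\begin{equation}\label{eqn-alpha}
\alpha:=\min\Big\{\frac{\lo(\zeta)}{8N},\ \frac{(L-1)\lo(\beta)}{6L}\Big\}.
\end{equation}
Choose $\theta\in(0,\beta)$ so that $\hi(\theta)\le\alpha/4$ and the closed neighborhoods $U_j:=\overline{B_\theta(I_j)}$ are disjoint. Let $U:=\bigcup_jU_j$, and note that $\Gamma\cup U\subset\BB A_{4,5}(0)$. Let $f\ge0$ be a smooth function which vanishes outside $U$ and equals a constant $M$ on each $B_{\theta/2}(I_j)$. We fix $M$ by the next lemma.

\begin{lem}\label{lem-cheap}
If $M$ is large enough, then for every regular metric $d$ the metric $d':=e^{-\xi f}\cdot d$ satisfies
\[
\diam(U_j;d')\le\alpha\quad\text{for all }j,\qquad\text{and}\qquad\diam(\Gamma\cup U;d')\le\lo(\zeta)/4\le a/4 .
\]
\end{lem}
\begin{proof}
Choose $t\in(0,\delta)$ with $\hi(t)<\lo(\theta/2)$. There is $m\in\BB N$, not depending on $d$, such that any two points of the same arc $I_j$ are linked by at most $m$ steps of Euclidean size at most $t$ between points of $I_j$. By (R2), each step can be made along a path of $d$-length less than $\lo(\theta/2)$. By (R1), this path stays in the region where $f=M$. Hence $\diam(I_j;d')\le me^{-\xi M}\lo(\theta/2)$, which is at most $\alpha/2$ for large $M$. Each point of $U_j$ is within $d$-distance $\alpha/4$ of $I_j$, so the first bound follows.

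The set $\Gamma\cup U$ is a cyclic chain of $2N$ sets, namely the $U_j$ and the closed gaps. Each has $d'$-diameter at most $\lo(\zeta)/(8N)$. This gives the second bound.
\end{proof}

\subsection{Geodesics for the lowered metric}\label{sec-cross}

\begin{lem}\label{lem-cross}
Let $d,\wt d$ be continuous length metrics such that $d$ is regular, $\wt d\le Ld$, and
\begin{equation}\label{eqn-runs}
\text{among any $n$ consecutive gaps, some gap $j$ satisfies }W_j(\wt d)\le W_j(d).
\end{equation}
Put $d':=e^{-\xi f}\cdot d$ and $\wt d':=e^{-\xi f}\cdot\wt d$. Let $z,w\notin B_7(0)$, and suppose that a $d$-geodesic $P$ from $z$ to $w$ meets $B_1(0)$. Then $P$ spends time at most $Na$ in $B_1(0)$. Moreover, for every $d'$-geodesic $P'$ from $z$ to $w$ there are $s<t$ such that $P'([s,t])\subset B_7(0)$ and
\[
L(t-s)-\wt d'(P'(s),P'(t))\ge\tfrac12(L-1)\lo(\beta).
\]
\end{lem}
\begin{proof}
\emph{Step 1: the ring shortens the distance from $z$ to $w$.} The path $P$ hits $\Gamma$ before its first visit to $B_1(0)$ and after its last. Let $\ell$ be the time between its first and last visits to $\Gamma$. By (R2) we have $\ell\le\diam(\Gamma;d)\le N\hi(\delta)\le Na$, which is the first assertion. By (R1) we have $\ell\ge a$. Lemma~\ref{lem-cheap} now gives
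\begin{equation}\label{eqn-gain}
d'(z,w)\le d(z,w)-\ell+\diam(\Gamma;d')\le d(z,w)-3a/4 .
\end{equation}

\emph{Step 2: $P'$ joins and leaves the ring at distant points.} By~\eqref{eqn-gain}, $P'$ must hit $U$. Let $\sigma_1$ and $\sigma_2$ be the first and last times at which it does so. Before $\sigma_1$ and after $\sigma_2$, its $d$-length and $d'$-length agree. Therefore
\[
d(z,w)\le d'(z,w)+d(P'(\sigma_1),P'(\sigma_2)).
\]
Comparing with~\eqref{eqn-gain} gives $d(P'(\sigma_1),P'(\sigma_2))\ge3a/4>\hi(\delta)$. So $|P'(\sigma_1)-P'(\sigma_2)|>\delta$ by (R2). Let $U_{i_1}$ and $U_{i_2}$ be the sets containing these two points. Then $i_1$ and $i_2$ are at distance more than $n$ in $\BB Z/N\BB Z$. Otherwise the two points would be within Euclidean distance $40(n+1)/N+2\theta\le\delta$.

\emph{Step 3: $P'$ crosses $n$ consecutive gaps.} Call $P'|_{[s,t]}$ a \emph{hop} if its endpoints lie in two different sets $U_i,U_{i'}$ and $P'((s,t))$ avoids $U$. There are finitely many hops, since the $U_j$ are disjoint compact sets. The $d$-length of a hop is $t-s$. Since $P'$ is a $d'$-geodesic, Lemma~\ref{lem-cheap} gives $t-s\le\lo(\zeta)/4$.

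Extend a hop at each end by a path of $d$-length at most $\alpha/2$, so as to obtain a path from $I_i$ to $I_{i'}$. Its $d$-length is at most $t-s+\alpha<\lo(\zeta)$. By (R1) and~\eqref{eqn-zeta}, it lies in some $B_\rho(y_j)$, and $\{i,i'\}=\{j-1,j\}$. We say that the hop \emph{crosses gap $j$}. The extended path shows that
\begin{equation}\label{eqn-hop}
t-s\ge W_j(d)-\alpha .
\end{equation}
Thus the successive hops describe a nearest-neighbor walk on $\BB Z/N\BB Z$ from $i_1$ to $i_2$. By Step 2, this walk crosses at least $n$ consecutive gaps.

\emph{Step 4: the saving.} By~\eqref{eqn-runs}, some hop $P'|_{[s,t]}$ crosses a gap $j$ with $W_j(\wt d)\le W_j(d)$. This hop lies in $B_\rho(y_j)\subset B_7(0)$. Since $\wt d'\le Ld'$, each of $U_{j-1}$ and $U_j$ has $\wt d'$-diameter at most $L\alpha$. Since also $\wt d'\le\wt d$,
\[
\wt d'(P'(s),P'(t))\le2L\alpha+W_j(\wt d)\le2L\alpha+W_j(d).
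\]
By (R1) we have $W_j(d)\ge\lo(\beta)$. Combining these bounds with~\eqref{eqn-hop} and~\eqref{eqn-alpha} gives
\[
L(t-s)-\wt d'(P'(s),P'(t))\ge(L-1)W_j(d)-3L\alpha\ge\tfrac12(L-1)\lo(\beta).\qedhere
\]
\end{proof}

\subsection{Definition of the event $E_S$}\label{sec-event}

\begin{proof}[Proof of Proposition~\ref{prop-ring}]
Fix $k$. For $S\in\mcl S_k$ and $j\in\BB Z/N\BB Z$, consider the event
\[
F_{S,j}:=\{W_j(\wt d_S)\le W_j(d_S)\}.
\]
It is unaffected by multiplying both metrics by the same number. So by~\eqref{eqn-local} it belongs to $\mcl F_{\varphi_S(B_\rho(y_j))}$. The gaps are translates of one another, so by Axiom IV$'$ its probability does not depend on $j$ or on $S\in\mcl S_k$. The same is true of the event defined by the reverse inequality, and one of the two events always occurs. After interchanging $D$ and $\wt D$ if necessary, we therefore have
\[
\BB P[F_{S,j}]\ge1/2\qquad\text{for all $S\in\mcl S_k$ and all $j$}.
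\]
Apply Lemma~\ref{lem-balls} to the field $h\circ\varphi_S$. By our choice of $\rho$, the probability that $n$ given consecutive events $F_{S,j}$ all fail is at most $2^{-n}+2^{-n}$. By a union bound and~\eqref{eqn-n}, the pair $(d_S,\wt d_S)$ satisfies~\eqref{eqn-runs} with probability at least $1-q$.

The law of $(h,f_S)_\nabla-\frac12(f_S,f_S)_\nabla$ is the same for all squares of all generations. Choose $\Lambda>0$ so that this variable is at least $-\Lambda$ with probability at least $1-q$.

Let $E_S$ be the event that this last bound holds, that $d_S$ and $\wt d_S$ are regular, and that $(d_S,\wt d_S)$ satisfies~\eqref{eqn-runs}. By Lemma~\ref{lem-regular}, $E_S\in\mcl F_{A_S}$ and $\BB P[E_S]\ge1-3q=\mathbf p$. This gives (A) and (B). By Weyl scaling,
\[
e^{-\xi f}\cdot d_S=\frk m_S^{-1}D_{h-f_S}(\varphi_S(\cdot),\varphi_S(\cdot)),
\]
and likewise for $\wt d_S$. In the setting of (C), Lemma~\ref{lem-cross} therefore shows that $\tau\le Na\frk m_S$, and that $P'$ has a segment in $B_S$ with saving at least $\frac12(L-1)\lo(\beta)\frk m_S$. So (C) holds with $\kappa:=(L-1)\lo(\beta)/(2Na)$.
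\end{proof}

\section{Proof of Theorem~\ref{thm-weak}}\label{sec-proof}

We continue to assume~\eqref{eqn-L} with $L>1$, and we take $\kappa,\Lambda,f$ from Proposition~\ref{prop-ring}. For each $K$, one of the two alternatives in that proposition holds for at least $K$ of the integers $k\in(K,3K]$. The same alternative does so for infinitely many $K$. Since~\eqref{eqn-L} is symmetric, we may assume that it is the statement as written. In what follows $K$ ranges over this infinite set, and $\mcl K$ is a set of $K$ such integers $k$. We will show that the first inequality in~\eqref{eqn-L} can be improved.
\medskip

\noindent\emph{Step 1: savings add up.} Fix distinct points $z,w\in\BB C$. Let $T:=D_h(z,w)$ and let $P:[0,T]\to\BB C$ be a $D_h$-geodesic from $z$ to $w$, selected so that $P(T\,\cdot)$ is a measurable function of $D_h/T$. (Any such selection will do, so we do not need uniqueness of geodesics.) Define
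\begin{align*}
Y(h)&:=L-\wt D_h(z,w)/T,\\
\tau_S(h)&:=T^{-1}\,\big|\{t:P(t)\in S\}\big|,\\
\Delta_S(h)&:=T^{-1}\sup\big\{L(t-s)-\wt D_h(P(s),P(t)):s\le t,\ P([s,t])\subset B_S\big\},
\end{align*}
with $\Delta_S(h):=0$ if $P$ misses $B_S$. These functionals are non-negative and are unaffected by adding a constant to the field.

Let $[s_i,t_i]$ be finitely many disjoint time intervals. Use the triangle inequality for $\wt D_h$ along $P$, and bound $\wt D_h$ by $LD_h$ on the complementary intervals. This gives
\[
\sum_i\Big(L(t_i-s_i)-\wt D_h(P(s_i),P(t_i))\Big)\le LT-\wt D_h(z,w)=TY(h).
\]
The squares of one generation can be divided into $14^2=196$ classes, within each of which the balls $B_S$ are disjoint. Hence a.s.
\begin{equation}\label{eqn-budget}
\sum_{S\in\mcl S_k}\Delta_S(h)\le196\,Y(h)\qquad\text{for every }k.
\end{equation}

\noindent\emph{Step 2: $P$ spends much of its time in good squares.} Fix $\ep\in(0,1/4)$ and $R>1$. Let $G$ be the event that
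\begin{enumerate}[(i)]
\item $P$ is contained in $B_R(0)$;
\item each point of $B_R(0)$ lies in at least $K/2$ squares $S$ with generation in $\mcl K$ for which $E_S$ occurs;
\item $\diam(B_S;D_h)\le\ep T$ for each square $S$ with generation in $\mcl K$ which meets $B_R(0)$.
\end{enumerate}
By Lemma~\ref{lem-cover}, property (A) and the continuity of $D_h$, we have $\BB P[G]\to1$ as $K\to\infty$ and then $R\to\infty$.

Let $\mcl Q$ be the deterministic set of squares $S$ with generation in $\mcl K$ such that $z,w\notin B_S$. Suppose that $G$ occurs and $t\in[T/4,3T/4]$. By (i) and (iii), each square with generation in $\mcl K$ which contains $P(t)$ belongs to $\mcl Q$. Integrating (ii) over these times gives
\begin{equation}\label{eqn-time}
\sum_{S\in\mcl Q}\tau_S(h)\one_{E_S}\ge K/4\qquad\text{on }G.
\end{equation}

\noindent\emph{Step 3: changing the field near one square.} Let $S\in\mcl Q$, and suppose that $G\cap E_S$ occurs and $\tau_S(h)>0$. Since $D_{h-f_S}(z,w)\le T$, property (C) gives
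\begin{equation}\label{eqn-convert}
\Delta_S(h-f_S)\ge\kappa\,\tau_S(h).
\end{equation}
Cutting a path at its first and last visits to the support of $f_S$, and then using (iii), shows that
\[
\wt D_h(z,w)\le\wt D_{h-f_S}(z,w)+\diam(B_S;\wt D_h)\le\wt D_{h-f_S}(z,w)+L\ep T .
\]
Using $D_{h-f_S}(z,w)\le T$ once more, we obtain
\begin{equation}\label{eqn-stable}
Y(h-f_S)\le L-\wt D_{h-f_S}(z,w)/T\le Y(h)+L\ep .
\end{equation}

Now let $\eta>0$ and define the functional $H_S:=\Delta_S\one_{\{Y\le\eta+L\ep\}}$. For each $S\in\mcl Q$,
\begin{equation}\label{eqn-one}
\kappa\,\BB E\big[\tau_S(h)\one_{E_S\cap G\cap\{Y(h)\le\eta\}}\big]\le\BB E\big[H_S(h-f_S)\one_{E_S}\big]\le e^\Lambda\,\BB E[H_S(h)].
\end{equation}
The first inequality follows from~\eqref{eqn-convert} and~\eqref{eqn-stable}. The second follows from property (B) and the Cameron--Martin formula~\eqref{eqn-cm}.
\medskip

\noindent\emph{Step 4: summing over squares.} Sum~\eqref{eqn-one} over $S\in\mcl Q$. Use~\eqref{eqn-time} on the left, and use~\eqref{eqn-budget} for each of the $K$ generations on the right. Writing $Y=Y(h)$, we get
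\[
\frac{\kappa K}4\,\BB P\big[G\cap\{Y\le\eta\}\big]\le196\,Ke^\Lambda\,\BB E\big[Y\one_{\{Y\le\eta+L\ep\}}\big].
\]
Divide by $K$. Then send $K\to\infty$, $R\to\infty$ and $\ep\to0$, in this order. With $C:=784e^\Lambda/\kappa$, the result is
\[
\BB P[Y\le\eta]\le C\,\BB E\big[Y\one_{\{Y\le\eta\}}\big]\le C\eta\,\BB P[Y\le\eta].
\]
For $\eta:=1/(2C)$ this forces $\BB P[Y\le\eta]=0$. In other words, a.s.
\[
\wt D_h(z,w)\le(L-\eta)D_h(z,w).
\]
The constant $\eta$ does not depend on $z$ or $w$. So a.s.\ this bound holds for all $z,w\in\BB Q^2$, and by continuity for all $z,w\in\BB C$. This contradicts the optimality of $L$ in~\eqref{eqn-L}. Hence $L=1$, and the theorem is proved.\qed

\section{Open problems}

We mention two settings which the argument above does not cover. First, Lemma~\ref{lem-regular} uses that the metrics induce the Euclidean topology. This fails for the supercritical metrics treated in~\cite{DG}.

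\begin{prob}
Can the gap construction be adapted to give a short proof of uniqueness in the supercritical phase?
\end{prob}

Second, Step 1 of Lemma~\ref{lem-cross} uses that a closed curve separates the plane. Analogs of weak LQG metrics in higher dimensions are studied in~\cite{CZ}.

\begin{prob}
Is there a replacement for the ring which proves uniqueness of these metrics in dimension three and higher?
\end{prob}

\end{document}
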